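\documentclass[aps,prl,reprint,amsmath,amssymb,nofootinbib]{revtex4-2}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newcommand{\dd}{\mathrm d}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{c_{\mathrm L}}
\newcommand{\Zg}{Z_{\mathrm{gh}}}
\newcommand{\Zf}{Z_{\mathrm{GFF}}}
\newcommand{\Zc}{Z_{\mathrm{cl}}}
\begin{document}
\title{Conformal moduli of planar Brownian surfaces via a differential KPZ relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Polyakov's theory of two-dimensional gravity predicts that the conformal moduli of a uniform random surface are distributed according to the product of the ghost and Liouville partition functions. Beyond the sphere and the disk, this was known for the annulus. We prove it for the Brownian sphere with any number of holes, including the pair of pants, and give the density explicitly in terms of circle domains. The proof turns a cancellation of central charges into a first-order differential equation on moduli space. It also gives the exact law of the Koebe uniformization of any number of disjoint self-avoiding loops.
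\end{abstract}
\maketitle

\textit{Introduction.---}
Large uniform random maps converge to continuum objects called Brownian surfaces~\cite{LGM,BM}. They are the probabilistic model of pure two-dimensional gravity. In conformal gauge, the same theory is an integral over moduli space of a Liouville field weighted by a ghost determinant~\cite{Polyakov,DDK}. For the sphere and the disk, which have no moduli, the two descriptions are known to agree~\cite{MS,AHS1}. For other topologies their agreement is a conjecture, formulated precisely in~\cite{DRV,Remy,GRV}.

Ang, Remy and Sun proved the conjecture for the annulus~\cite{ARS}. They showed that the field is Liouville given the modulus, and then recovered the law of the modulus from that of the boundary lengths. Recently Cai, Jin, Sun and Wu~\cite{CJSW} extended this kind of inversion to correlation functions with one modulus. Their key observation is that the Ward identities at central charges $c$ and $26-c$, once combined with ghosts, make all descendant contributions cancel. A sphere with $n\ge3$ holes has $3n-6$ moduli but only $n$ boundary lengths, so lengths alone cannot determine the moduli in general. Area and length statistics of surfaces with several holes have been computed~\cite{ACSW,SWX}. To our knowledge, the law of the moduli was open for every $n\ge3$.

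In this Letter we determine that law for all $n$. We use a cancellation resembling that of~\cite{CJSW}, only at level two, but at an arbitrary point of the surface. The level-two descendant is the Schwarzian derivative of a random uniformizing map. Its coefficient is $26$ in the Ward identity of the loops that bound the holes, and $\cL=26$ in the Liouville stress tensor. Eliminating it gives one differential equation for each direction in moduli space.

Several ingredients have earlier sources. Deriving Ward identities from conformal restriction goes back to~\cite{KS,CP}. It was developed in~\cite{BJ,GQW}, and for several loops in~\cite{JSW}. Identifying the field by local resampling follows~\cite{ARS}. The number $26$ arises as in the classical computation of the ghost anomaly~\cite{BSch}, and our resummation over conjugacy classes adapts that of~\cite{MT}.

We first state the main formula~\eqref{eq:main} and the relation~\eqref{eq:kpz} behind it. We then derive both and work out examples. Deterministic lemmas are proved in the Supplementary Material (SM).

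\textit{Main results.---}
Set $\gamma=\sqrt{8/3}$ and $Q=\gamma/2+2/\gamma$, so that $\cL=1+6Q^2=26$. The Gaussian free field (GFF) has covariance $-\log|u-u'|$. A conformal map acts on fields by $\psi^*\phi=\phi\circ\psi+Q\log|\psi'|$, and boundary length is the chaos measure $e^{\gamma\phi/2}$. The letter $C$ denotes constants in $(0,\infty)$ that depend only on $n$.

Let $\LF_{\hat{\mathbb C}}$ be the law of $h-2Q\log\max(|u|,1)+s$, where $h$ is a whole-plane GFF with mean zero on the unit circle and $s$ is sampled from $e^{-2Qs}\dd s$. This is the Brownian sphere in a Haar-random embedding~\cite{MS,AHS1}. Let $W$ be Werner's measure on self-avoiding loops~\cite{Werner}. Sample $(\phi,\eta_1,\dots,\eta_n)$ from $\LF_{\hat{\mathbb C}}\otimes W^{\otimes n}$, restricted to loops whose closed interiors are disjoint. Let $\Omega\ni\infty$ be their common exterior and $\ell_j$ the length of $\eta_j$.

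Let $\Theta$ be the space of $n$-tuples $\theta=(a_j,r_j)_j$ of disjoint closed disks, with centers $a_j$ and radii $r_j$. Write $C_j$ for the circles and $D_\theta\ni\infty$ for the exterior. By Koebe's theorem there are a unique $\theta$ and a unique conformal map
\[
\psi:D_\theta\to\Omega,\qquad \psi(w)=w+O(1/w).
\]
The \emph{Brownian sphere with $n$ holes}, $\BS_n$, is the law of $(\theta,\psi^*\phi)$ weighted by $\prod_j\ell_j^{5/2}$. The weight divides out the partition functions of the Brownian disks that fill the holes. For $n=1,2$ this gives the Brownian disk and annulus~\cite{AHS2,ARS}, again in a Haar-random embedding (see SM).

We next describe the Liouville field on $D_\theta$. Let $m_\theta$ be the harmonic function with
\begin{equation}\label{eq:mean}
\begin{aligned}
m_\theta&=-nQ\log|w|+o(1)&&\text{at }\infty,\\
\partial_r m_\theta&=-Q/r_j&&\text{on }C_j ,
\end{aligned}
\end{equation}
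where $\partial_r$ is the radial derivative from $a_j$. The second condition says that $C_j$ is a geodesic for $e^{2m_\theta/Q}|\dd w|^2$, so it is conformally invariant. With $\bar m_j$ the average of $m_\theta$ on $C_j$, put
\[
\Zc(\theta)=\prod_j r_j^{Q^2}e^{Q\bar m_j/2}.
\]
Let $P_\theta$ be the law of $m_\theta+h_\theta+s$, with $h_\theta$ a Neumann GFF and $s$ Lebesgue distributed. Then $\Zc P_\theta$ is the Liouville field with an insertion $\alpha=(2-n)Q$ at $\infty$. The field $\LF_\theta$ without insertion is defined by the identity
\begin{equation}\label{eq:insertion}
R^{2Q\alpha-\alpha^2/2}e^{\alpha\phi_R}\,\LF_\theta=\Zc P_\theta\quad\text{on }\{|w|<R\}
\end{equation}
for all large $R$, where $\phi_R$ is the average on $|w|=R$. These identities are consistent by Girsanov's theorem.

Let $G$ be the group generated by the reflections $\sigma_j$ in $C_j$, and $\Gamma$ its orientation-preserving subgroup. Each $g\in\Gamma\setminus\{1\}$ has a multiplier $q_g$ with $|q_g|<1$. Define
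\begin{equation}\label{eq:Z}
\Zg=\prod_{[g]}\prod_{k\ge2}(1-q_g^k),\qquad
\Zf=\prod_{[g]}\prod_{k\ge1}(1-q_g^k)^{-1/2},
\end{equation}
where $[g]$ runs over the primitive conjugacy classes of $\Gamma$, with $g$ and $g^{-1}$ counted separately. Both products converge when the disks are small compared with their distances. We will show that $Z=\Zg\Zf$ extends from this region to a positive real-analytic function on $\Theta$. Finally, let $\dd\theta=\prod_jr_j^{-3}\dd^2a_j\dd r_j$ be the M\"obius-invariant measure on $\Theta$.

Our main theorem is that, for every $n\ge1$,
\begin{equation}\label{eq:main}
\boxed{\ \BS_n(\dd\theta,\dd\phi)=C\,Z(\theta)\,\dd\theta\;\LF_\theta(\dd\phi).\ }
\end{equation}
Here $\Zg\dd\theta$ is the ghost measure of the bosonic string in Schottky coordinates~\cite{DFLS}. The products~\eqref{eq:Z} are the regularized determinants with their conformal anomaly removed~\cite{MT}. Thus \eqref{eq:main} is Polyakov's formula.

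There is a companion statement without gravity. Let $R_j$ be the conformal radius of the interior of $\eta_j$ seen from a point $z_j$ in it. On loops with disjoint closed interiors, set
\begin{equation}\label{eq:nu}
\nu=\prod_{i<j}|z_i-z_j|^{-Q^2}\prod_jR_j^{Q^2/2-2}\,\dd^2z_j\,W(\dd\eta_j).
\end{equation}
Let $\rho$ be the law of $\theta$ under $\nu$. It is locally finite (see SM), and we prove that
\begin{equation}\label{eq:rho}
\rho(\dd\theta)=C\,Z(\theta)\,\Zc(\theta)\,\dd\theta .
\end{equation}

Both formulas come from one relation. For $w\in D_\theta\setminus\{\infty\}$, let $\V_w$ be the complex vector field on $\Theta$ given by Schiffer variation at $w$; it is written out in~\eqref{eq:V}. Let $G_\theta$ be the Neumann Green function, and put
\begin{equation}\label{eq:T}
\begin{aligned}
A^\circ(x,y)&=\sum_{g\in\Gamma\setminus\{1\}}\frac{g'(y)^2}{x-gy},\\
T^{\rm gh}(w)&=(2\partial_x+\partial_y)A^\circ(x,y)\big|_{x=y=w},\\
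T^{\rm GFF}(w)&=-\Big[\partial_x\partial_yG_\theta+\tfrac1{2(x-y)^2}\Big]_{x=y=w},\\
T^{\rm cl}(w)&=Q\,\partial^2m_\theta-(\partial m_\theta)^2 .
\end{aligned}
\end{equation}
The differential KPZ relation states that
\begin{equation}\label{eq:kpz}
\boxed{\int\Big[\V_wf-\big(T^{\rm gh}+T^{\rm GFF}+T^{\rm cl}\big)(w)f\Big]\rho(\dd\theta)=0}
\end{equation}
for every smooth $f$ with compact support in $\{\theta:w\in D_\theta\}$.

\textit{Derivation of the relation \eqref{eq:kpz}.---}
We use two published probabilistic results.

(I1) The restriction of $W$ to the loops in a domain is conformally invariant. Loops that lie in a bounded set and have diameter at least $\delta>0$ have finite mass~\cite{Werner}.

(I2) Let $\QD$ be the quantum disk measure. Its boundary length has law $C\ell^{-7/2}\dd\ell$, and its Haar-random embedding is a multiple of the Liouville field on the disk~\cite{AHS1}. Under $\LF_{\hat{\mathbb C}}\otimes W$ with a single loop, $(\theta,\psi^*\phi)$ has law $C\ell^{-5/2}\dd\theta\,\LF_\theta$. Given this pair, the interior of the loop is a sample of $\QD$ conditioned to have length $\ell$~\cite{AHS1,AHS2}.

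\textit{A neutral measure.}
Let $F_j$ map the unit disk conformally onto the interior of $\eta_j$, with $F_j(0)=z_j$. Let $X_j$ be the average of $F_j^*\phi$ on the circle of radius $1/2$. Starting from $\LF_{\hat{\mathbb C}}\otimes W^{\otimes n}$, sample each $z_j$ from the measure
\begin{equation}\label{eq:mark}
R_j^{-2}e^{QX_j}\,\dd^2z_j ,
\end{equation}
and insert $\alpha$ at $\infty$ by the weight in~\eqref{eq:insertion}, with $R\to\infty$. Since $\psi'(\infty)=1$, this insertion is the same in the coordinates $w$ and $u=\psi(w)$. The resulting measure $\mathcal N$ has three descriptions.

(a) The image under $F_j$ of the uniform measure on the circle of radius $1/2$ has logarithmic potential $-\log|u-z_j|$ in $\Omega$, and energy $-\log(R_j/2)$. The total charge is $nQ+\alpha=2Q$. By Girsanov's theorem, $\mathcal N$ is therefore obtained by sampling the loops and points from $C\nu$, and then taking the field in $\Omega$ to be
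\[
m+h+s,\qquad m(u)=-Q\sum_j\log|u-z_j|,
\]
with $h$ a whole-plane GFF and $s$ Lebesgue distributed.

(b) The measure $R_j^{-2}\dd^2z_j$ is hyperbolic area. By (I2), weighting $\QD$ by the total mass of~\eqref{eq:mark} gives a multiple of the Liouville field on the disk weighted by $e^{QX_j}$. That field has a Lebesgue zero mode, so its length has law $C\dd\ell/\ell$. Hence the total mass of~\eqref{eq:mark} has conditional mean $C\ell_j^{5/2}$. By (I1), the other loops and their weights depend only on the surface outside $\eta_j$. We can thus integrate out the interiors one at a time. It follows that, under $\mathcal N$, the pair $(\theta,\psi^*\phi)$ has law $C\,\BS_n$ with $\alpha$ inserted at $\infty$.

(c) Integrate out only the interior of $\eta_i$, and map the exterior of $\eta_i$ to the exterior of a round disk. The factor $\ell_i^{5/2}$ cancels the factor $\ell_i^{-5/2}$ in (I2). Condition on that disk and on the images of the other loops and points; these data determine $\theta$. By Girsanov's theorem, the field is then a Neumann GFF plus a Lebesgue constant plus a mean $m^{(i)}$. This mean is harmonic outside the other loops, makes the circle a geodesic, and has the same singularity at $\infty$ as $m_\theta$.

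\textit{The field given the moduli.}
Write $\varphi=\psi^*\phi$. We claim that, given $\theta$, the field $\varphi$ has law $P_\theta$. As $\mathcal N$ is invariant under adding constants, we may work modulo constants. The conditional law given $\theta$ is then a probability measure, because $\rho$ is locally finite.

Let $\zeta$ be smooth, with compact support in $D_\theta\setminus\{\infty\}$ and integral zero. Solve $-\Delta k=2\pi\zeta$ with Neumann boundary conditions. Take a partition of unity that is locally constant near the circles and near $\infty$. Use it to write $k=\sum_ik_i$, where $k_i$ vanishes near $C_j$ for $j\ne i$. All of these choices can be made measurably in $\theta$.

Set $(f_1,f_2)_\nabla=\frac1{2\pi}\int\nabla f_1\cdot\nabla f_2$, and pull $m^{(i)}$ back to $D_\theta$. By (c) and the Cameron--Martin theorem, translating $\varphi$ by $k_i$ multiplies its law by
\[
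\exp\big[(\varphi-m^{(i)},k_i)_\nabla-\tfrac12(k_i,k_i)_\nabla\big].
\]
The function $m^{(i)}-m_\theta$ is harmonic, is regular at $\infty$, and has zero normal derivative on $C_i$. It is therefore orthogonal to $k_i$, and we may replace $m^{(i)}$ by $m_\theta$. The density now depends only on $(\theta,\varphi)$, so the statement holds conditionally on $\theta$ alone. Composing the $n$ translations and taking total masses gives
\[
\E\Big[e^{\int(\varphi-m_\theta)\zeta}\,\Big|\,\theta\Big]=e^{(k,k)_\nabla/2}.
\]
This proves the claim.

\textit{The Liouville Ward identity.}
By (a), given the loops and points, $\varphi$ is Gaussian with mean $M=\psi^*m$ and covariance $-\log|\psi(x)-\psi(y)|$. Comparing first and second moments with the claim, we get $\E[\partial M|\theta]=\partial m_\theta$ and
\begin{multline*}
\E\Big[\partial M(x)\partial M(y)-\frac{\psi'(x)\psi'(y)}{2(\psi(x)-\psi(y))^2}\,\Big|\,\theta\Big]\\
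=\partial m_\theta(x)\partial m_\theta(y)+\partial_x\partial_yG_\theta .
\end{multline*}
The distortion bounds in the SM allow us to differentiate the first identity, and to let $y\to x$ in the second after subtracting the double pole. Write $\{\psi,w\}$ for the Schwarzian derivative and $T=Q\partial^2m-(\partial m)^2$. We have
\begin{gather*}
\frac{\psi'(x)\psi'(y)}{(\psi(x)-\psi(y))^2}-\frac1{(x-y)^2}\ \longrightarrow\ \frac16\{\psi,x\},\\
Q\partial^2M-(\partial M)^2=\psi'^2\,T\circ\psi+\frac{Q^2}2\{\psi,w\}.
\end{gather*}
Therefore
\begin{equation}\label{eq:WardL}
\E\Big[\psi'^2\,T\circ\psi+\frac{1+6Q^2}{12}\{\psi,w\}\,\Big|\,\theta\Big]=T^{\rm GFF}+T^{\rm cl}.
\end{equation}

\textit{The Ward identity of the loops.}
Fix $u_0\in\mathbb C$, and move all loops and points by $u\mapsto u+\epsilon/(u-u_0)$. By (I1), this preserves $W$ on loops whose interiors stay away from $u_0$. The other factors in~\eqref{eq:nu} have logarithmic derivative
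\[
-\sum_j\frac{Q^2/4}{(z_j-u_0)^2}+\sum_{i<j}\frac{Q^2/2}{(z_i-u_0)(z_j-u_0)}=-T(u_0)
\]
with respect to $\partial_\epsilon$, the holomorphic derivative at $\epsilon=0$. Hence
\begin{equation}\label{eq:ibp}
\int\big(\partial_\epsilon H-T(u_0)H\big)\dd\nu=0 .
\end{equation}
We apply this with $\chi=\psi^{-1}$ and
\[
H=f\big(\theta,\chi(u_0)\big)\,\overline{\chi'(u_0)}\big/\chi'(u_0),
\]
and $H=0$ if $u_0\notin\Omega$. Here $f(\theta,w)$ is smooth, with compact support in $\{w\in D_\theta\setminus\{\infty\}\}$. By the SM, $H$ is supported on a set of finite measure on which $u_0$ stays away from the loops, and its $\epsilon$-derivatives are bounded. This justifies~\eqref{eq:ibp}.

Let $w=\chi(u_0)$. The Schiffer formulas~\eqref{eq:schiffer} give $\partial_\epsilon\theta=\chi'^2\V_w$. Expanding them at $u=u_0$ gives
\begin{align*}
\partial_\epsilon\chi&=\chi'^2A^\circ-\tfrac32\chi'',\\
\partial_\epsilon\log\chi'&=\chi'^2\partial_xA^\circ+\tfrac14(\chi''/\chi')^2-\tfrac23\chi'''/\chi',\\
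\partial_\epsilon\overline\chi&=\chi'^2\,\overline B,\qquad
\partial_\epsilon\log\overline{\chi'}=\chi'^2\,\overline{\partial_xB}.
\end{align*}
The kernels are evaluated at $x=y=w$, and $B(x,y)$ is holomorphic in $x$ and antiholomorphic in $y$.

Now integrate $\partial_\epsilon H$ over $u_0$, using $|\chi'|^2\dd^2u_0=\dd^2w$. The terms with $B$ form the total derivative $\partial_{\bar w}(\overline Bf)$ and drop out. The terms with $A^\circ$ give
\[
\int(A^\circ\partial_wf-f\,\partial_xA^\circ)\,\dd^2w=-\int T^{\rm gh}f\,\dd^2w .
\]
In the term $-\frac32\chi''\partial_wf$, write $\partial_wf=\partial_{u_0}f/\chi'$ and integrate by parts in $u_0$. The terms that still involve higher derivatives of $\chi$ then add up to $H$ times
\[
\Big(\frac32+\frac23\Big)\frac{\chi'''}{\chi'}-\Big(3+\frac14\Big)\Big(\frac{\chi''}{\chi'}\Big)^2=\frac{26}{12}\{\chi,u_0\}.
\]
Since $\{\chi,u_0\}=-\chi'^2\{\psi,w\}$, Equation~\eqref{eq:ibp} becomes
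\begin{multline}\label{eq:WardM}
\iint\Big[\V_wf-T^{\rm gh}f\\
-\Big(\psi'^2\,T\circ\psi+\frac{26}{12}\{\psi,w\}\Big)f\Big]\dd^2w\,\dd\nu=0 .
\end{multline}
Because $1+6Q^2=26$, the random quantity in parentheses is exactly the one averaged in~\eqref{eq:WardL}. Conditioning on $\theta$ eliminates it. Taking $f$ of product form and using continuity in $w$ proves~\eqref{eq:kpz}.

\textit{Derivation of the formula \eqref{eq:main}.---}
The real and imaginary parts of the fields $\V_w$ span the tangent space of $\Theta$, and all coefficients in~\eqref{eq:kpz} are real-analytic in $\theta$ (see SM). In local coordinates, \eqref{eq:kpz} therefore implies a distributional system $\partial_a\rho=\lambda_a\rho$, with one equation for each coordinate and with real-analytic $\lambda_a$. The space $\Theta$ is connected and $\rho\ne0$. So $\rho=e^L\dd\theta$ with $L$ real-analytic, and
\[
\V_wL=-\operatorname{div}\V_w-T^{\rm gh}-T^{\rm GFF}-T^{\rm cl},
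\]
where the divergence is taken with respect to $\dd\theta$. In the SM we prove that, for small disks,
\begin{equation}\label{eq:three}
\begin{aligned}
\V_w\log\Zg&=-\operatorname{div}\V_w-T^{\rm gh},\\
\V_w\log\Zf&=-T^{\rm GFF},\\
\V_w\log\Zc&=-T^{\rm cl}.
\end{aligned}
\end{equation}
Thus $e^L/\Zc=C\Zg\Zf$ on the connected region of small disks. The left side is positive and real-analytic on all of $\Theta$. This gives the continuation of $Z$ and proves~\eqref{eq:rho}.

By (a), (b) and the conditional law of the field, $\BS_n$ with $\alpha$ inserted at $\infty$ equals $CZ\,\dd\theta\,\Zc P_\theta$. Removing the insertion by~\eqref{eq:insertion} proves~\eqref{eq:main}.

\textit{Examples.---}
To pass from embedded surfaces to moduli, we divide $\dd\theta$ by the Haar measure of the M\"obius group. A circle is a unit spacelike vector in $\mathbb R^{3,1}$. Up to sign, the inner products of these vectors are the inversive distances
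\[
\delta_{ij}=\frac{|a_i-a_j|^2-r_i^2-r_j^2}{2r_ir_j}>1 .
\]
For $n=2,3$ the quotient measure is $|\det\mathsf G|^{(3-n)/2}\prod_{i<j}\dd\delta_{ij}$, where $\mathsf G$ is the Gram matrix.

\textit{The annulus.}
Write $\delta_{12}=\cosh t$ and $q=e^{-2t}$. The quotient measure is $\sinh^2t\,\dd t$. There are two primitive classes, both with multiplier $q$. Moreover $\alpha=0$ and $\Zc=q^{Q^2/4}=q^{25/24}$, and $P_\theta$ is the free field on the flat cylinder. The density of $t$ in front of $P_\theta$ is therefore proportional to
\[
\frac{(1-q)^2}{q}\,q^{25/24}\,\frac{\prod_{k\ge2}(1-q^k)^2}{\prod_{k\ge1}(1-q^k)}=q^{1/24}\prod_{k\ge1}(1-q^k).
\]
This is the Dedekind function found in~\cite{ARS}. Here it is obtained without any formula for boundary lengths.

\textit{The pair of pants.}
The three inversive distances are global coordinates on the moduli space, and the quotient measure is flat. As a measure on surfaces,
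\begin{equation}\label{eq:pants}
\BS_3=C\int_{(1,\infty)^3}Z(\theta)\,\LF_\theta\ \dd\delta_{12}\,\dd\delta_{23}\,\dd\delta_{13}.
\end{equation}
Weighting both sides by a function of the area and the three lengths gives the law of the moduli in the corresponding ensemble.

\textit{KPZ coupling with several moduli.}
Consider a conformally invariant random object, sampled independently of the field given $\theta$. Let $\mathcal Z(\theta)$ be the Euclidean probability of some event for this object. By~\eqref{eq:main}, its quantum counterpart with cosmological constants $\mu,\mu_1,\dots,\mu_n$ is
\[
C\int\mathcal Z(\theta)\,Z(\theta)\,\LF_\theta\big[e^{-\mu\,\mathrm{Area}-\sum_j\mu_j\ell_j}\big],
\]
integrated against the quotient measure. This extends the coupling formula that is the starting point of~\cite{ARS,CJSW} to pure gravity on every planar surface.

\textit{Conclusion.---}
We have proved Polyakov's formula for the Brownian sphere with any number of holes. The loops satisfy a Ward identity with anomaly $26$, and the Liouville field satisfies one with central charge $26$. Together they close into an equation for the moduli, so no integral transform has to be inverted.

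Two questions are not settled here. First, we defined $\BS_n$ in the continuum, by cutting Brownian disks out of the Brownian sphere. We have not identified it, for $n\ge3$, with the limit of maps with $n$ boundaries constructed in~\cite{BM}. Second, surfaces with handles cannot be cut out of the sphere, and the conjecture for them requires a further argument.

\clearpage
\onecolumngrid
\section{Supplementary Material}

\subsection{Embeddings and distortion bounds}

The welding theorem of~\cite{AHS2} concerns unembedded surfaces. We explain how it gives the embedded form (I2). A M\"obius map is determined by its $2$-jet $(z,z',z'')$ at a point, and Haar measure is $|z'|^{-6}\dd^2z\,\dd^2z'\,\dd^2z''$. Any conformal map $\chi$ acts on jets with real Jacobian $|\chi'|^6$, so it preserves this measure. The normalization $\psi(w)=w+O(1/w)$ matches the $2$-jets at $\infty$. Hence a Haar-random embedding of the sphere with $\infty\in\Omega$ induces a Haar-random embedding of $\Omega$ as a circle domain containing $\infty$. For $n=1$, Haar measure disintegrates into $\dd\theta$ and the Haar measure of the disk. Together with the embedding theorems of~\cite{AHS1}, this gives (I2).

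Now let $\theta$ range over a compact subset of $\Theta$. The normalized univalent maps $\psi$ form a compact family. So $\psi$, its derivatives and $1/\psi'$ are uniformly bounded on compact subsets of $D_\theta\setminus\{\infty\}$, and the loops lie in a fixed bounded set.

Surround $C_j$ by two slightly larger concentric circles. By compactness, their images are a definite distance apart, and the inner image encloses $\eta_j$. Therefore the loops keep a definite distance from each other, and from the image of any compact subset of $D_\theta$. The ring between $\eta_j$ and the outer image has bounded modulus, so the diameter of $\eta_j$ is bounded below.

Since $Q^2/2-2=1/12>0$, the density in~\eqref{eq:nu} is bounded on these configurations. By (I1), $\rho$ is locally finite. The same bounds control $\partial M$, $T\circ\psi$ and $\{\psi,w\}$ on compact sets.

\subsection{Schiffer variation of circle domains}

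Extend $u+\epsilon/(u-u_0)$ from $\{|u-u_0|\ge\delta\}$ to the small disk by $u+\epsilon\delta^{-2}\overline{(u-u_0)}$. Pull the Beltrami coefficient of this map back to $D_\theta$, and extend it to a $G$-invariant coefficient $\mu$. Let $f^\epsilon=x+O(1/x)$ solve the Beltrami equation for $\mu$. It conjugates each $\sigma_j$ to a reflection $\sigma_j^\epsilon$. So it maps $D_\theta$ to the new circle domain, and
\[
\chi^\epsilon\big(u+\epsilon/(u-u_0)\big)=f^\epsilon(\chi(u))\qquad\text{for }|u-u_0|>\delta .
\]
By~\cite{AB}, $f^\epsilon$ is real-analytic in $\epsilon$, with first-order term $\frac1\pi\int\mu(\xi)(x-\xi)^{-1}\dd^2\xi$. Put $w=\chi(u_0)$ and $\varepsilon=\epsilon\chi'(u_0)^2$. By the mean value property, this first-order term is
\begin{equation}\label{eq:X}
X(x)=\varepsilon A(x,w)+\bar\varepsilon B(x,w),\qquad
A(x,y)=\frac1{x-y}+A^\circ(x,y),\qquad
B(x,y)=\sum_{g\in G\setminus\Gamma}\frac{(\bar\partial g(y))^2}{x-gy}.
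\end{equation}
The series converge because the images of a small disk around $y$ have finite total area. Thus
\begin{equation}\label{eq:schiffer}
\partial_\epsilon\theta=\chi'(u_0)^2\V_w,\qquad
\partial_\epsilon\chi(u)=\chi'(u_0)^2A(\chi(u),w)-\frac{\chi'(u)}{u-u_0},\qquad
\partial_\epsilon\overline{\chi(u)}=\chi'(u_0)^2\,\overline{B(\chi(u),w)}.
\end{equation}
These formulas extend to $u=u_0$ by Cauchy's formula. All bounds are uniform on the compact families above.

To write $\V_w$, regard $a_j,\bar a_j,r_j^2$ as independent complex variables. Then $\sigma_j:\bar x\mapsto a_j+r_j^2/(\bar x-\bar a_j)$ is a general M\"obius map, and $\dd\theta$ is Haar measure in each $\sigma_j$. Define
\[
P^e(x,y)=\frac{(x-e)^3}{(y-e)^3(x-y)},\qquad P^\infty(x,y)=\frac1{x-y}.
\]
This is the unique vector field in $x$ with a simple pole of residue one at $y$ and a triple zero at $e$. It is therefore M\"obius covariant, as a vector field in $x$ and a quadratic differential in $y$. Each difference $P^e-P^{e'}$ is a M\"obius vector field in $x$. Differentiating $f^\epsilon\sigma_j=\sigma_j^\epsilon f^\epsilon$ and using $\sigma_j(\infty)=a_j$ gives
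\begin{equation}\label{eq:V}
(\V_w\sigma_j)\circ\sigma_j^{-1}=\sum_{g\in\Gamma}g'(w)^2\,(P^\infty-P^{a_j})(\,\cdot\,,gw).
\end{equation}

Any tangent vector to $\Theta$ is produced by a smooth isotopy that is affine near each circle and is the identity near $\infty$. Its Beltrami coefficient $\mu$ has compact support in $D_\theta\setminus\{\infty\}$, and the tangent vector equals $\frac1\pi\int(\mu\V_w+\overline{\mu\V_w})\,\dd^2w$. Hence the real and imaginary parts of the $\V_w$ span.

Finally, $X$, $m_\theta$ and $G_\theta$ solve linear elliptic boundary problems on $D_\theta$. For $X$, the condition is that its normal component on each $C_j$ is a motion of that circle. The same isotopies move these problems to a fixed domain, with coefficients analytic in $\theta$. So $\V_w$, $\Zc$ and the quantities~\eqref{eq:T} are real-analytic in $\theta$.

\subsection{Variation of the multipliers}

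In the rest of the SM the disks are small, so that all series below converge geometrically in the word length. For $g\ne1$ with attracting and repelling fixed points $p_g^+$ and $p_g^-$, set
\[
\Phi_g(w)=\frac{(p_g^+-p_g^-)^2}{(w-p_g^+)^2(w-p_g^-)^2}.
\]
Choose a coordinate in which $gx=qx$, so that $\Phi_g=x^{-2}$. The variation of $g$ is $X(qx)-qX(x)$. Hence $\delta\log q$ is minus the sum of the residues of $X\Phi_g$ in a fundamental annulus of $g$. If $g$ is the $\kappa_g$-th power of a primitive element, then \eqref{eq:X} gives $\V_w\log q_g=-\kappa_g\sum_{g_1\sim g}\Phi_{g_1}(w)$, where $g_1$ runs over the conjugates of $g$. Summing over all nontrivial conjugacy classes, we obtain
\begin{equation}\label{eq:mult}
\V_w\sum_{\text{classes}}\frac{F(q_g)}{\kappa_g}=-\sum_{g\ne1}q_gF'(q_g)\,\Phi_g(w)
\end{equation}
for every $F$ that is holomorphic in the unit disk and vanishes at $0$. The sum on the left equals $-\log\Zg$ for $F=q^2/(1-q)$, and $2\log\Zf$ for $F=q/(1-q)$.

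\subsection{The ghost factor}

Put $t_g^e(w)=(2\partial_x+\partial_y)\big[g'(y)^2P^e(x,gy)\big]_{x=y=w}$. Then $T^{\rm gh}=\sum_{g\ne1}t_g^\infty$. Computing in the coordinate in which $gx=qx$ gives
\[
t_g^{p_g^-}=-\frac{2q_g^2-q_g^3}{(1-q_g)^2}\,\Phi_g .
\]
By~\eqref{eq:mult}, $\V_w\log\Zg=-\sum_{g\ne1}t_g^{p_g^-}$. The first line of~\eqref{eq:three} is therefore equivalent to
\begin{equation}\label{eq:div}
\operatorname{div}\V_w=-\sum_{g\ne1}\big(t_g^\infty-t_g^{p_g^-}\big).
\end{equation}

The images of $D_\theta$ under $G$ are the vertices of a tree rooted at $D_\theta$. Its edges are the circles that separate adjacent images. An edge has type $j$ if it is an image of $C_j$, and $\Gamma$ acts freely and transitively on the edges of each type. A variation of $\sigma_j$ slides the far side of each edge of type $j$ relative to its near side, by a M\"obius vector field. The slide at one such edge determines the slides at the others.

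For an edge $E$, let $e$ and $e'$ be the images of $\infty$ in its near and far vertices, and put $y_E=(P^e-P^{e'})(\cdot,w)$. By covariance, \eqref{eq:V} says that $\V_w=\sum_E\V_E$, where $\V_E$ is the variation whose slide at $E$ is $y_E$.

Haar measure is bi-invariant. So $\operatorname{div}\V_E$ is the trace of the following linear map on M\"obius fields: apply the variation with slide $Y$ at $E$, and record the change of $y_E$ in the frame of the near vertex of $E$. Two kinds of slides contribute.

The slide at $E$ itself moves $e'$. It changes $y_E(x)$ by $-3Y(e')(x-e')^2/(w-e')^4$. This map has rank one, and its image vanishes at $x=e'$, so its trace is zero.

The other contributions come from edges $E_1=gE$, $g\ne1$, that lie between the root and $E$. The slide at $E_1$ is $Y_1=\pm g_*Y$, with the plus sign when $g$ sends the near side of $E$ to the near side of $E_1$. In the frame of $E$, this slide moves $w$ by $-Y_1(w)$. It therefore changes $y_E$ by $-\big(Y_1(w)\partial_w+2Y_1'(w)\big)y_E$. The trace is $-(2\partial_x+\partial_y)$ applied to $\pm g_*(P^e-P^{e'})(x,y)$ at $x=y=w$, where $g_*$ acts on $x$. By covariance it equals
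\[
-\big(t_g^{e_1}-t_g^{e_1'}\big),
\]
where $e_1$ and $e_1'$ are the near and far points of $E_1$.

Now fix $g\ne1$. It acts on the tree by translation along an axis. An edge $E_1$ lies between the root and $g^{-1}E_1$ in exactly two cases. Either it lies between the root and the axis, or it lies on the axis, on the side of $p_g^-$ as seen from the root. These are the edges of the ray from the root to $p_g^-$. Along this ray the points $e_1$ run from $\infty$ to $p_g^-$, so the sum telescopes to $-(t_g^\infty-t_g^{p_g^-})$. The rearrangement is legitimate, since the terms for an edge $E$ at depth $d$ are geometrically small in $d$ and there are at most $d$ of them. This proves~\eqref{eq:div}.

\subsection{The Liouville factor}

By the method of images, $G_\theta(x,y)=-\sum_{g\in G}\log|x-gy|$ when tested against functions of integral zero. Orientation-reversing images do not contribute to $\partial_x\partial_yG_\theta$. Hence
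\[
T^{\rm GFF}(w)=\frac12\sum_{g\ne1}\frac{g'(w)}{(w-gw)^2}=\frac12\sum_{g\ne1}\frac{q_g}{(1-q_g)^2}\,\Phi_g(w).
\]
With~\eqref{eq:mult}, this is the second line of~\eqref{eq:three}.

For the third line, note that $m_\theta$ is the critical point of
\[
S_\theta(\varphi)=\lim_{R\to\infty}\Big[\frac1{4\pi}\int_{D_\theta\cap\{|w|<R\}}|\nabla\varphi|^2-\frac{n^2Q^2}2\log R\Big]-Q\sum_j\bar\varphi_j
\]
among functions with $\varphi=-nQ\log|w|+o(1)$, where $\bar\varphi_j$ is the average on $C_j$. Green's formula gives $S_\theta(m_\theta)=-\frac Q2\sum_j\bar m_j$. Thus $\log\Zc=Q^2\sum_j\log r_j-S_\theta(m_\theta)$.

Since $m_\theta$ is critical, we may vary $\theta$ with the function held fixed. On $C_j$, let $\mathbf n=(x-a_j)/r_j$, let a dot denote the arclength derivative, and let $v=\delta r_j+\operatorname{Re}(\delta a_j/\mathbf n)$ be the radial displacement. The tangential displacement is $r_j\dot v$. Using~\eqref{eq:mean} and one integration by parts along each circle, we find
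\[
\delta\log\Zc=\frac1{4\pi}\sum_j\oint_{C_j}\Big(\frac{Q^2}{r_j^2}+\dot m_\theta^2-2Q\ddot m_\theta\Big)v\,|\dd x| .
\]
By harmonicity and~\eqref{eq:mean}, the expression in parentheses equals $4\mathbf n^2T^{\rm cl}$. In particular, $\mathbf n^2T^{\rm cl}$ is real on $C_j$.

For the Schiffer variation~\eqref{eq:X} we have $v=\operatorname{Re}(X/\mathbf n)$, and $XT^{\rm cl}=O(x^{-3})$ at $\infty$. The residue theorem gives
\[
\delta\log\Zc=2\operatorname{Re}\sum_j\frac1{2\pi i}\oint_{C_j}XT^{\rm cl}\,\dd x=-2\operatorname{Re}\big(\varepsilon\,T^{\rm cl}(w)\big).
\]
This is the third line of~\eqref{eq:three}.

\end{document}
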